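\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{obs}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Estimate}{\textnormal{\texttt{Estimate}}}
\newcommand{\Split}{\textnormal{\texttt{Split}}}

\newenvironment{algo}[2]{\medskip\noindent\textbf{Algorithm #1:} {\itshape #2}
  \begin{enumerate}[(i)]\setlength{\itemsep}{0pt}}{\end{enumerate}}

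\title{Almost-linear-time Estimation of Output Probabilities\\ of Shallow Quantum Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is \#P-hard to compute an output probability of a constant-depth quantum circuit. For estimating one to
inverse-polynomial additive error, on $n$ qubits with unrestricted connectivity, the best classical bound we
know of is $n^{O(\log n)}$, due to Bravyi, Gosset and Liu. We give a deterministic algorithm which achieves
additive error $\eps$ with $O(n^{1+\delta}+\eps^{-\delta})$ operations, for every fixed depth and every
$\delta>0$. The dependence on $\eps$ is therefore better than that of quantum amplitude estimation. The
algorithm uses a graded cluster expansion to reduce the problem to exact counting instances of size
$O(\log(n/\eps))$, to which the recent subexponential-time counting algorithms apply. We obtain the same
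running time, with relative error, for counting the satisfying assignments of a DNF formula of any fixed width.
\end{abstract}

\section{Introduction}\label{sec:intro}

A quantum circuit of \emph{depth} $d$ consists of $d$ layers of one- and two-qubit unitary gates, where the
gates in each layer act on disjoint qubits. Any two qubits may share a gate. The \emph{output probabilities}
of an $n$-qubit circuit $U$ are the numbers $|\langle x|U|0^n\rangle|^2$ for $x\in\{0,1\}^n$. It follows from
work of Terhal and DiVincenzo~\cite{TD} that computing them exactly is \#P-hard even when the depth is a small
constant. A quantum computer can estimate them to additive error $\eps$ by running the circuit $O(\eps^{-2})$
times, or by using it $O(\eps^{-1})$ times in amplitude estimation~\cite{BHMT}.

Whether this task gives a super-polynomial quantum advantage at constant depth is a central case of the
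\emph{quantum mean value problem} of Bravyi, Gosset and Movassagh~\cite{BGM}. They found a polynomial-time
classical algorithm for circuits on a two-dimensional grid, and a subexponential one in general. The later
improvements are listed in Table~\ref{tab:history}. For unrestricted connectivity, the best bound we are aware
of is the quasi-polynomial one of Bravyi, Gosset and Liu~\cite{BGL}.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Algorithm & Connectivity & Running time\\
\hline
\rule{0pt}{2.6ex}Bravyi, Gosset and Movassagh~\cite{BGM} & two-dimensional grid & $O(n^{1+2c})$, randomised\\
Coble and Coudron~\cite{CC}; Dontha et al.~\cite{DTSCC} & grid of fixed dimension & $n^{\poly(\log n)}$\\
Bravyi, Gosset and Liu~\cite{BGL} & grid of fixed dimension & $n^{O(\log\log n)}$\\
Bravyi, Gosset and Movassagh~\cite{BGM} & arbitrary & $2^{\widetilde O(\sqrt n)}$\\
Bravyi, Gosset and Liu~\cite{BGL} & arbitrary & $n^{O(\log n)}$\\
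\hline
\rule{0pt}{2.6ex}This paper & arbitrary & $O(n^{1+\delta})$ for every $\delta>0$\\
\hline
\end{tabular}
\end{center}
\caption{Classical algorithms for estimating an output probability of a constant-depth circuit to additive
error $n^{-c}$, for a constant $c$.}\label{tab:history}
\end{table}

Our main result is that almost-linear time suffices, for every architecture and every inverse-polynomial
error. We count arithmetic operations and comparisons; bit complexity is discussed in
Section~\ref{sec:conclusion}.

\begin{theorem}\label{thm:main}
Fix a positive integer $d$ and a real number $\delta>0$. There is a deterministic algorithm which, given an
$n$-qubit circuit $U$ of depth $d$, one-qubit Hermitian operators $O_1,\dots,O_n$ with
$0\preceq O_j\preceq I$, and $\eps\in(0,1)$, computes
\[
 \mu=\langle 0^n|U^\dagger(O_1\otimes\dots\otimes O_n)U|0^n\rangle
\]
to additive error $\eps$ using $O(n^{1+\delta}+\eps^{-\delta})$ operations.
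\end{theorem}

Taking each $O_j$ to be $|0\rangle\langle0|$, $|1\rangle\langle1|$ or $I$ gives every output probability and
every marginal probability. The depth affects only the implicit constant (which is enormous), and not the
exponents. Thus, for $\delta<1$, the algorithm is asymptotically faster than amplitude estimation once $\eps$
is a sufficiently small inverse power of $n$. Theorem~\ref{thm:main} has the following consequences.

\begin{cor}\label{cor:main}
Fix $d$ and $\delta>0$. The following can be computed deterministically for depth-$d$ circuits on $n$ qubits.
\begin{enumerate}[(i)]
\item The value $\mu$ of Theorem~\ref{thm:main}, if it is non-zero, to relative error $\eps$, using
$O(n^{1+\delta}+(\mu\eps)^{-\delta})$ operations.
\item The overlap $|\langle 0^n|U_1^\dagger U_2|0^n\rangle|$ of two circuits, and the magnitude
$|\langle0^n|U^\dagger PU|0^n\rangle|$ for any Pauli string $P$, to additive error $\eps$, using
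$O(n^{1+\delta}+\eps^{-\delta})$ operations.
\end{enumerate}
\end{cor}

Like~\cite{BGL}, we do not determine the \emph{sign} of a Pauli expectation value, so that part of the mean
value problem is not settled here.

A bound of the form $\eps^{-\delta}$ includes, at exponentially small $\eps$, an exact algorithm with running
time $2^{\delta n}$. It therefore has to rest on the recent refutations of the Exponential Time
Hypothesis~\cite{OpenAI,Claude}. We use them as a black box, in the form proved by Gaspers~\cite{Gaspers}
(Theorem~\ref{thm:ring} below). Parameterised consequences of these algorithms have been studied by Kundu et
al.~\cite{KPSXZ}; in our setting the parameter is the number of bits of precision. If the black box is
replaced by brute force, our proof still gives a running time of $(n/\eps)^{O(1)}$. The absence of a
super-polynomial quantum advantage thus does not depend on those preprints.

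The same strategy applies to a classical problem. For a DNF formula with $m$ terms, the randomised algorithm
of Karp, Luby and Madras~\cite{KLM} approximates the number of satisfying assignments with $O(m\eps^{-2})$
steps. When the terms have at most $k$ literals, for fixed $k$, there are deterministic fully polynomial
schemes~\cite{LV,Trevisan,DETT}. In all of these the exponent of $1/\eps$ grows with $k$; in~\cite{DETT}, for
example, it is $O(k\log k)$. We show that it can be made arbitrarily small.

\begin{theorem}\label{thm:dnf}
Fix a positive integer $k$ and a real number $\delta>0$. There is a deterministic algorithm which, given a DNF
formula with $m$ terms of at most $k$ literals each and $\eps\in(0,1)$, computes the fraction of satisfying
assignments to relative error $\eps$ in time $O(m^{1+\delta}+\eps^{-\delta})$.
\end{theorem}

Without the bound on the width, such a result would solve CNF-SAT for polynomial-size formulas in time
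$O(2^{\delta n})$ for every $\delta>0$.

\subsection{Proof Sketch}\label{sec:sketch}

Let $Q_j=U^\dagger(I-O_j)U$. These operators commute, each acts on boundedly many qubits, and $\mu$ is the
expectation of $\prod_j(I-Q_j)$ in the state $|0^n\rangle$. Let $a_j$ be the expectation of $Q_j$, and let $L$
be roughly $\log(n/\eps)$. Either $\mu$ is negligible or $\sum_j a_j=O(L)$; a bound of this kind also
underlies~\cite{BGL}. Expanding the product, we can then restrict attention to terms with $O(L)$ factors.
However, there are $n^{\Theta(L)}$ such terms, and small terms cannot simply be discarded, since there are so
many of them. We proceed in three steps.

\medskip\noindent\textbf{Step 1:} Replace each $Q_j$ by $t^{r_j}Q_j$, where $t$ is a formal variable and $r_j$
is about $\log(1/a_j)$. Show that $\mu$ is determined, to within $\eps$, by the first $O(L)$ coefficients of
two polynomials in $t$.

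\medskip\noindent\textbf{Step 2:} Write these coefficients as tensor networks, and contract the networks with
$2^{\delta L}$ operations, times a polynomial in their size.

\medskip\noindent\textbf{Step 3:} Reduce the size of the networks so far that this polynomial factor is also
at most $2^{\delta L}$.

\medskip\noindent Step~1 is carried out in Section~\ref{sec:series}. It uses Barvinok's interpolation
method~\cite{Barvinok,PR}, with an auxiliary variable as in~\cite{HPR}. Expansions of this kind have been
applied to shallow circuits~\cite{BGM} and to commuting projectors~\cite{MW} when every $Q_j$ is small. Here
$O(L)$ of the $Q_j$ may be large, and the polynomial may have zeros anywhere, so we cannot take its logarithm.
Instead, we divide it by the polynomial of the small operators and bound the quotient.

The choice of $r_j$ is what makes Step~2 possible. Since $\sum_j 2^{-r_j}=O(L)$, an index $j$ can be named
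with about $r_j$ bits, so every term of degree $O(L)$ has a description of $O(L)$ bits. In
Section~\ref{sec:holant} we distribute this description among a constant number of constraints, obtaining
instances to which Theorem~\ref{thm:ring} applies. For Step~3, we observe that few indices have small $r_j$,
and that a term contains only boundedly many indices with large $r_j$. The indices far from all those with
small $r_j$ can then be handled in almost-linear time by listing connected sets of constant size. This is done
in Section~\ref{sec:compute}, which also sets out the algorithm.

In a DNF formula, a variable may occur in many terms, so there is no locality to exploit. In
Section~\ref{sec:dnf} we instead branch until the formula is either negligible or of size $O(\log(1/\eps))$.
Finally, we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:conclusion}.

\section{Definitions and notation}\label{sec:notation}

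We write $[m]=\{1,\dots,m\}$. The symbol $\log$ denotes the base-$2$ logarithm and $\ln$ the natural one. For
an operator $A$ on $n$ qubits, $\langle A\rangle$ means $\langle0^n|A|0^n\rangle$. Implicit constants may
depend on $d$, $k$ and $\delta$.

\begin{defn}\label{def:system}
Let $k\ge2$. A \emph{$k$-local system} is a list $\calQ=(Q_1,\dots,Q_m)$ of pairwise commuting Hermitian
operators with $0\preceq Q_j\preceq I$. Each $Q_j$ is given as a matrix on a set $\supp(j)$ of at most $k$
qubits, and each qubit lies in at most $k$ of these sets. We define
\[
 Z(\calQ)=\Big\langle\prod_{j\in[m]}(I-Q_j)\Big\rangle,\qquad a_j=\langle Q_j\rangle,\qquad
 w(T)=(-1)^{|T|}\Big\langle\prod_{j\in T}Q_j\Big\rangle\quad(T\subseteq[m]).
\]
\end{defn}

The \emph{dependency graph} $G$ has vertex set $[m]$, and joins two indices if their supports meet.
Connectivity, components and distances of indices always refer to $G$. We write $N[T]$ for the set of indices
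at distance at most~$1$ from $T$, and we put $\Delta=k^2$, so that $|N[T]|\le\Delta|T|$. There are at most
$\Delta^{2s}$ connected sets of size $s$ containing a given index, since each is the vertex set of a walk of
length $2s-2$ from that index.

An instance of \emph{Ring CSP} over a commutative ring $\calR$ has variables with finite domains, and
constraints, each of which is an $\calR$-valued function of some of the variables. Its \emph{partition
function} is the sum, over all assignments, of the product of the constraints. The \emph{width} of a
constraint is the sum of the logarithms of the domain sizes of its variables, and the \emph{total width} is
the sum of the widths of all constraints. The following is the only substantial result that we use without
proof.

\begin{theorem}[{\cite[Theorem 1 and Corollary 2]{Gaspers}}]\label{thm:ring}
Let $\beta>0$.
\begin{enumerate}[(i)]
\item There is a constant $C_\beta\ge1$, independent of the ring, such that the partition function of a Ring
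CSP instance with total width $W$ and largest constraint width $B$ can be computed deterministically with
$C_\beta^B2^{\beta W}$ operations, besides those needed to read the instance. Here a ring operation counts as
one operation.
\item For each fixed $k$, the satisfying assignments of a $k$-CNF formula on $n$ variables can be counted
deterministically in time $O(2^{\beta n})$, besides the time needed to read it.
\end{enumerate}
\end{theorem}

We will prove our running times in the form $O(m(m/\eps)^\gamma)$ for every $\gamma>0$. This is enough, by the
following observation, whose two cases are $1/\eps\le m^{2/\delta}$ and $m<\eps^{-\delta/2}$.

\begin{obs}\label{obs:young}
If $m\ge1$, $0<\eps<1$, $0<\delta\le1$ and $\gamma=\delta^2/3$, then
$m(m/\eps)^\gamma\le m^{1+\delta}+\eps^{-\delta}$.
\end{obs}

\section{Contracting networks whose non-zero terms are cheap}\label{sec:holant}

Let $H=(V,E)$ be a multigraph without loops, and let $E_v$ be the set of edges at $v$. Suppose that each
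vertex $v$ has a function $f_v$, given as a table, from subsets of $E_v$ to a commutative ring $\calR$. Define
\[
 \wt(S)=\prod_{v\in V}f_v(S\cap E_v)\quad(S\subseteq E),\qquad \Hol(H)=\sum_{S\subseteq E}\wt(S).
\]
Suppose also that each edge has a positive integer \emph{cost} $c_e$. For $S\subseteq E$, write
$c(S)=\sum_{e\in S}c_e$ and $\nu(S)=\sum_{e\in S}2^{-c_e}$. For all $E'\subseteq E$ and $\kappa\ge0$, we have
\begin{equation}\label{eq:count}
 |\{S\subseteq E' : c(S)\le\kappa\}|\le\sum_{S\subseteq E'}2^{\kappa-c(S)}
 =2^\kappa\prod_{e\in E'}(1+2^{-c_e})\le2^{\kappa+2\nu(E')}.
\end{equation}
This family is closed under taking subsets, so it can be listed with polynomial work per member.

\begin{lemma}\label{lem:holant}
For every positive integer $D$ and every $\theta>0$ there is a constant $C$ with the following property.
Suppose that $H$ has maximum degree at most $D$, that $N=|V|+|E|\ge2$, and that we are given a positive integer
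$W$ such that
\begin{enumerate}[(a)]
\item $\nu(E)\le W$, and
\item $\wt(S)=0$ whenever $c(S)>W$.
\end{enumerate}
Then $\Hol(H)$ can be computed with $(N+W)^C\,2^{\theta W}$ operations.
\end{lemma}
\begin{proof}
First replace each $c_e$ by $\min\{c_e,\lceil\log N\rceil\}$. This preserves~(b), and now $\nu(E)\le2W$. Let
$g$ be a positive integer, to be chosen later in terms of $\theta$, and fix an order on $V$.

Given $S\subseteq E$, define the \emph{load} of a vertex $v$ to be $\nu(E_v)+c(S\cap E_v)$. This is at most
$D(\log N+2)$. The load of a set of vertices is the sum of the loads of its members. Call a non-empty interval
$I$ of vertices \emph{legal} under $S$ if every proper initial segment of $I$ has load less than $6W/g$, and
either $I$ has load at least $6W/g$ or $I$ contains the last vertex. Legality depends only on which edges
touching $I$ belong to $S$, and a legal interval has load at most
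\[
 B=6W/g+D(\log N+2).
\]
Each $S$ has exactly one partition of $V$ into legal intervals, namely the one found by scanning the vertices
in order. If $c(S)\le W$, then $V$ has load at most $6W$, so this partition has at most $g+1$ parts.

For a partition $I_1,\dots,I_p$ of $V$, write $E_{ab}=E_{ba}$ for the set of edges between $I_a$ and $I_b$, and
$E_{aa}$ for the set of edges inside $I_a$. A \emph{profile} is a partition into $p\le g+1$ intervals, together
with non-negative integers $\kappa_{ab}=\kappa_{ba}$ for $a\ne b$, such that
\begin{equation}\label{eq:profile}
 \sum_{a<b}\kappa_{ab}\le W,\qquad\text{and}\qquad
 \nu(E_{aa})+\sum_{b\ne a}\big(\kappa_{ab}+\nu(E_{ab})\big)\le B\quad\text{for all }a.
\end{equation}
There are at most $N^g(W+1)^{(g+1)^2}$ profiles. Say that $S$ \emph{fits} the profile if all its intervals are
legal under $S$, and $c(S\cap E_{ab})=\kappa_{ab}$ for all $a\ne b$. Every set $S$ fits at most one profile,
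and every set with $c(S)\le W$ fits exactly one. By~(b), it is therefore enough to compute, for each profile,
the total weight of the sets which fit it.

Fix a profile. We form a Ring CSP instance with a variable $S_{ab}$ for each pair $a<b$, whose domain is the
family of subsets of $E_{ab}$ of cost $\kappa_{ab}$. (If some domain is empty, then no set fits.) There is one
constraint for each interval $I_a$, depending on the variables $S_{ab}$ with $b\ne a$. Its value is the sum of
$\prod_{v\in I_a}f_v(S\cap E_v)$, where $S=S_{aa}\cup\bigcup_{b\ne a}S_{ab}$, over those
$S_{aa}\subseteq E_{aa}$ for which $I_a$ is legal under $S$. The partition function of this instance is the
required total weight.

By~\eqref{eq:count}, the domain of $S_{ab}$ has size at most $2^{\kappa_{ab}+2\nu(E_{ab})}$. Hence,
by~\eqref{eq:profile}, each constraint has width at most $2B$, and the total width is at most $2(W+4W)=10W$.
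Only sets $S_{aa}$ of cost at most $B$ contribute to a constraint, and there are at most $2^{3B}$ of these.
The whole instance can thus be tabulated with $2^{5B}\poly(N+W)$ operations.

Now apply Theorem~\ref{thm:ring}(i) with $\beta=\theta/20$. The cost per profile is at most
$(32C_\beta^2)^B\,2^{\theta W/2}\poly(N+W)$. Choose $g$ so that $(32C_\beta^2)^{6/g}\le2^{\theta/2}$. Then
$(32C_\beta^2)^B\le2^{\theta W/2}N^{O(1)}$, and the lemma follows.
\end{proof}

\section{Approximating $Z(\calQ)$ by truncated series}\label{sec:series}

Throughout this section and the next, $\calQ$ is a $k$-local system with $m$ operators.

\subsection{Preprocessing}

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}[(i)]
\item If $T'\cap N[T]=\emptyset$, then $w(T\cup T')=w(T)w(T')$.
\item For all $T$, $w(T)$ is real and $|w(T)|\le\prod_{j\in T}a_j^{1/\Delta}$.
\item $0\le Z(\calQ)\le\exp(-\sum_ja_j/\Delta)$.
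\item Deleting $Q_j$ from $\calQ$ increases $Z(\calQ)$ by an amount in $[0,a_j]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(i) holds because $|0^n\rangle$ is a product state. The operators $Q_j$ can be diagonalised
simultaneously, so there are random variables $q_j\in[0,1]$ such that
$\langle\prod_{j\in T}Q_j\rangle=\mathbb{E}\prod_{j\in T}q_j$ for all $T$. In particular,
$Z(\calQ)=\mathbb{E}\prod_j(1-q_j)$, which gives~(iv).

Colour $G$ properly with $\Delta$ colours, and let $J$ be a colour class. Dropping factors in $[0,1]$ and then
using~(i), we obtain
\[
 |w(T)|\le\prod_{j\in T\cap J}a_j\qquad\text{and}\qquad
 0\le Z(\calQ)\le\prod_{j\in J}(1-a_j)\le\exp\Big(-\sum_{j\in J}a_j\Big).
\]
Taking the geometric mean over the $\Delta$ colour classes gives (ii) and~(iii).
\end{proof}

Lemma~\ref{lem:basic} will allow us to assume that the system has the following form.

\begin{defn}\label{def:reduced}
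For an integer $L\ge4$, the system $\calQ$ is \emph{$L$-reduced} if $m\le2^L$, $\sum_ja_j\le\Delta L$, and
$a_j>2^{-L}$ for all $j$.
\end{defn}

Until Section~\ref{sec:algorithm}, we assume that $\calQ$ is $L$-reduced. We use the parameters
\[
 b=\frac1{3\Delta^22^\Delta},\qquad \eta=b^{2\Delta},\qquad R=2^{1/(2\Delta)},\qquad
 M=\frac{\Delta L}{\eta},\qquad K=2\Delta(2L+2\Delta M+3\Delta).
\]
Both $M$ and $K$ are integers, and $L\le M\le K\le C_0L$ for a constant $C_0$ depending only on $k$.

\begin{defn}\label{def:rank}
An index $j$ is \emph{heavy} if $a_j>\eta$, and \emph{light} otherwise. We write $\calH$ and $\calL$ for the
sets of heavy and light indices. The \emph{rank} $r_j$ is $0$ if $j$ is heavy and $\lfloor\log(1/a_j)\rfloor$
if $j$ is light. We put $r(T)=\sum_{j\in T}r_j$ and $w_t(T)=w(T)t^{r(T)}$. For $X\subseteq[m]$, let
\[
 Z_X(t)=\Big\langle\prod_{j\in X}(I-t^{r_j}Q_j)\Big\rangle=\sum_{T\subseteq X}w_t(T).
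\]
\end{defn}

Thus $Z(\calQ)=Z_{[m]}(1)$. Light indices have positive rank, so $Z_X(0)=1$ for all $X\subseteq\calL$. Every
index satisfies $2^{-r_j}\le a_j/\eta$, and so
\begin{equation}\label{eq:mass}
 |\calH|\le\sum_j2^{-r_j}\le M.
\end{equation}
If $j$ is light, then $a_j^{1/\Delta}R^{r_j}\le a_j^{1/(2\Delta)}\le b$. Hence, by Lemma~\ref{lem:basic}(ii),
\begin{equation}\label{eq:weight}
 |w_t(T)|\le b^{|T\cap\calL|}\qquad\text{whenever }|t|\le R.
\end{equation}
Finally, the value of $b$ ensures that, for every index $j$,
\begin{equation}\label{eq:animals}
 \sum_{\substack{T\ni j\\T\text{ connected}}}(2^\Delta b)^{|T|}\le\sum_{s\ge1}(\Delta^22^\Delta b)^s=\frac12.
\end{equation}

\subsection{The light indices}

The next lemma is proved by the standard induction for polymer models, due to Dobrushin~\cite{Dobrushin}.

\begin{lemma}\label{lem:light}
Let $t$ be a complex number with $|t|\le R$, and let $X\subseteq\calL$. Then $Z_X(t)\ne0$, and
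$|Z_X(t)/Z_{X\setminus\{j\}}(t)-1|\le1/2$ for all $j\in X$. Consequently,
$|Z_{X\setminus A}(t)/Z_X(t)|\le2^{|A|}$ for every set $A$ of indices.
\end{lemma}
\begin{proof}
The last statement follows from the others by deleting the elements of $A\cap X$ one at a time. We use
induction on $|X|$; the case $X=\emptyset$ is trivial. Let $j\in X$. Grouping the subsets of $X$ that contain
$j$ by the component $T$ in which $j$ lies, Lemma~\ref{lem:basic}(i) gives
\[
 Z_X=Z_{X\setminus\{j\}}+\sum_{\substack{j\in T\subseteq X\\T\text{ connected}}}w_t(T)\,Z_{X\setminus N[T]}.
\]
By induction, $Z_{X\setminus\{j\}}\ne0$ and $|Z_{X\setminus N[T]}/Z_{X\setminus\{j\}}|\le2^{\Delta|T|}$. The
result now follows from \eqref{eq:weight} and~\eqref{eq:animals}.
\end{proof}

By Lemma~\ref{lem:light}, the functions
\[
 \Lambda(t)=\ln Z_\calL(t)\qquad\text{and}\qquad \Gamma(t)=Z_{[m]}(t)/Z_\calL(t)
\]
are analytic on a neighbourhood of the disc $|t|\le R$, where we take the branch with $\Lambda(0)=0$. Their
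Taylor coefficients are real, and $Z(\calQ)=e^{\Lambda(1)}\Gamma(1)$.

\subsection{Restoring the heavy indices}

\begin{lemma}\label{lem:heavy}
If $|t|\le R$, then $|\Lambda(t)|\le m$ and $|\Gamma(t)|\le4^{\Delta M}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:light}, $\Lambda$ is a sum of at most $m$ principal logarithms of numbers within distance
$1/2$ of~$1$. This gives the first bound.

For the second, split each subset of $[m]$ into the union $T$ of its components that meet $\calH$, and the
remainder. This gives
\[
 Z_{[m]}=\sum_Tw_t(T)\,Z_{\calL\setminus N[T]},
\]
where $T$ ranges over the sets all of whose components meet $\calH$. By Lemma~\ref{lem:light}
and~\eqref{eq:weight},
\[
 |\Gamma(t)|\le\sum_T(2^\Delta)^{|T\cap\calH|}\,(2^\Delta b)^{|T\cap\calL|}.
\]
Each component of $T\cap\calL$ contains an element of $N[\calH]$. We may therefore specify $T\cap\calL$ by
choosing, for each $j\in N[\calH]$, either nothing or one connected set containing~$j$. Using
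\eqref{eq:animals} and~\eqref{eq:mass}, and the fact that $\Delta\ge4$, we obtain
\[
 |\Gamma(t)|\le(1+2^\Delta)^{|\calH|}(3/2)^{\Delta|\calH|}\le(2\cdot3^\Delta)^{|\calH|}\le4^{\Delta M}.\qedhere
\]
\end{proof}

Let $\widehat\Lambda$ and $\widehat\Gamma$ be the values at $t=1$ of the degree-$K$ Taylor polynomials of
$\Lambda$ and $\Gamma$ about~$0$.

\begin{lemma}\label{lem:truncate}
We have $\widehat\Lambda\le2^{-L}$, $|\widehat\Gamma|\le2$ and
$|e^{\widehat\Lambda}\,\widehat\Gamma-Z(\calQ)|\le3\cdot2^{-L}$.
\end{lemma}
\begin{proof}
Put $\tau=2^{-L}\le1/16$. By Lemma~\ref{lem:heavy}, both functions are bounded by $2^{L+2\Delta M}$ on the
disc of radius $R$. Since $1/(R-1)\le3\Delta$, Cauchy's estimate bounds each truncation error by
\[
 2^{L+2\Delta M}\,\frac{R^{-K}}{R-1}\le2^{-L}\cdot\frac{3\Delta}{2^{3\Delta}}\le\tau.
\]
By Lemma~\ref{lem:basic}, $0\le Z_{[m]}(1)\le Z_\calL(1)\le1$, so $\Lambda(1)\le0$ and $0\le\Gamma(1)\le1$. This
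gives the first two bounds. Moreover,
\[
 |e^{\widehat\Lambda}\widehat\Gamma-e^{\Lambda(1)}\Gamma(1)|
 \le e^{\widehat\Lambda}\,|\widehat\Gamma-\Gamma(1)|+|e^{\widehat\Lambda}-e^{\Lambda(1)}|
 \le e^\tau\tau+(e^\tau-1)\le3\tau.\qedhere
\]
\end{proof}

\section{Computing the truncated series}\label{sec:compute}

From now on we work in the ring $\calR=\mathbb{C}[t]/(t^{K+1})$. A ring operation takes $\poly(L)$ arithmetic
operations. So do the inverse and logarithm of an element with constant term~$1$, and the exponential of an
element with constant term~$0$.

\subsection{Systems with few indices}

\begin{lemma}\label{lem:few}
For every $\theta>0$ there is a constant $C_1=C_1(k,\theta)$ such that, for every $Y\subseteq[m]$, we can
compute $Z_Y$ in $\calR$ with $(|Y|+L)^{C_1}2^{\theta L}$ operations.
\end{lemma}
\begin{proof}
We may assume that $|Y|\ge2$. Define a multigraph $H$ on $Y$ as follows. For each qubit $v$, list the indices
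$j\in Y$ with $v\in\supp(j)$ in increasing order, and join consecutive ones by an edge labelled~$v$. The
maximum degree of $H$ is at most $2k$.

Given a set $S$ of edges and an index $j\in Y$, define $x,y\in\{0,1\}^{\supp(j)}$ as follows. We have $x_v=1$
exactly when $S$ contains an edge labelled $v$ from a smaller index to $j$, and $y_v=1$ exactly when $S$
contains an edge labelled $v$ from $j$ to a larger index. Let
\[
 f_j(S\cap E_j)=\langle y|\,(I-t^{r_j}Q_j)\,|x\rangle.
\]
Each qubit starts and ends in the state $|0\rangle$, and the edges record its intermediate basis states.
Hence $\Hol(H)=Z_Y$.

Give each edge labelled $v$ the cost $1+\min\{r_j: j\in Y,\ v\in\supp(j)\}$, and put $W=3\Delta K$. We check
the hypotheses of Lemma~\ref{lem:holant}. For each $j$, at most $\Delta$ edges have labels in $\supp(j)$. So
$\nu(E)\le\Delta M\le W$ by~\eqref{eq:mass}, which is~(a).

For~(b), expand $\wt(S)$ as a sum over the set $T$ of indices at which we choose the summand $-t^{r_j}Q_j$
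rather than $I$. Consider a term which is non-zero in $\calR$. It has $r(T)\le K$, and so
$|T|\le r(T)+|\calH|\le2K$. If a qubit $v$ lies in no support of an index of $T$, then only identity matrices
act on it, so no edge labelled $v$ belongs to $S$. Every edge of $S$ is therefore labelled by a qubit in
$\supp(j)$ for some $j\in T$, and it then costs at most $1+r_j$. It follows that
$c(S)\le\Delta(|T|+r(T))\le W$, which proves~(b).

Since $W\le3\Delta C_0L$, the result follows from Lemma~\ref{lem:holant} with $\theta/(3\Delta C_0)$ in place
of~$\theta$.
\end{proof}

\subsection{Removing the distant indices}

Fix a positive integer $s$. Call an index \emph{faint} if $r_j>K/s$, and \emph{visible} otherwise. Every faint
index is light. By~\eqref{eq:mass}, there are at most $2^{K/s}M$ visible indices. A set $T$ with $r(T)\le K$
contains fewer than $s$ faint indices.

For a set $A$ of faint indices, define the formal power series
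\[
 \varphi(A)=\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}\ln Z_{A'},\qquad\text{so that}\qquad
 \ln Z_A=\sum_{A'\subseteq A}\varphi(A').
\]
By a \emph{cluster} we mean a non-empty connected set of fewer than $s$ faint indices.

\begin{lemma}\label{lem:cluster}
If a set $A$ of faint indices is not a cluster, then $\varphi(A)=0$ in $\calR$.
\end{lemma}
\begin{proof}
Clearly $\varphi(\emptyset)=0$. Suppose that $A$ splits into non-empty parts $A_1$ and $A_2$ with no edges
between them. Then $\ln Z_{A'}=\ln Z_{A'\cap A_1}+\ln Z_{A'\cap A_2}$ for all $A'\subseteq A$, and the
alternating sum of each of these two terms vanishes.

It remains to consider $|A|\ge s$. Replace each $t^{r_j}$ by a separate variable $z_j$. Setting $z_j=0$ for
any $j\in A$ makes the terms of $\varphi(A)$ cancel in pairs, so $\varphi(A)$ is divisible by
$\prod_{j\in A}z_j$. In terms of $t$, it is divisible by $t^{r(A)}$, and $r(A)>K$.
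\end{proof}

\begin{lemma}\label{lem:localise}
Let $X\subseteq[m]$, and let $Y$ be the set of indices in $X$ at distance at most $2s$ from a visible index
in~$X$. Then, in $\calR$,
\[
 Z_X=Z_Y\cdot\exp\Big(\sum_A\varphi(A)\Big),
\]
where the sum is over the clusters $A\subseteq X$ with $A\not\subseteq Y$.
\end{lemma}
\begin{proof}
Let $F$ be the set of faint indices in $X$. Let $\mathcal{T}$ be the family of sets $T\subseteq X$ with
$r(T)\le K$ such that every component of $T$ contains a visible index. A set $T\in\mathcal{T}$ has fewer than
$s$ faint indices, so all its elements are within distance $s-1$ of a visible index in $X$. In particular,
$T\subseteq Y$. Separating the components that contain a visible index from the others, we obtain
\[
 Z_X=\sum_{T\in\mathcal{T}}w_t(T)\,Z_{F\setminus N[T]}\qquad\text{and}\qquad
 Z_Y=\sum_{T\in\mathcal{T}}w_t(T)\,Z_{(F\cap Y)\setminus N[T]}
\]
in $\calR$. By Lemma~\ref{lem:cluster}, $\ln Z_{F\setminus N[T]}-\ln Z_{(F\cap Y)\setminus N[T]}$ is the sum of
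$\varphi(A)$ over the clusters $A\subseteq F$ with $A\not\subseteq Y$ and $A\cap N[T]=\emptyset$. The last
condition is redundant, because a cluster in $F$ which meets $N[T]$ lies within distance $2s$ of a visible
index in $X$, and hence inside $Y$. Corresponding terms of the two sums therefore differ by the stated factor,
which does not depend on~$T$.
\end{proof}

\begin{cor}\label{cor:series}
For every $\gamma>0$ and every $X\subseteq[m]$, we can compute $Z_X$ in $\calR$ with
$O((m+1)2^{\gamma L})$ operations.
\end{cor}
\begin{proof}
Let $\theta=\gamma/3$, let $C_1$ be as in Lemma~\ref{lem:few}, and take $s=\lceil C_0C_1/\theta\rceil$. The set
$Y$ of Lemma~\ref{lem:localise} can be found by breadth-first search, and
$|Y|\le\Delta^{2s}2^{K/s}M$. Since $C_1K/s\le\theta L$, Lemma~\ref{lem:few} computes $Z_Y$ with
$2^{2\theta L}\poly(L)$ operations. There are $O(m)$ clusters, and they can be listed in $O(m)$ steps. Each
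involves boundedly many qubits, so its value $\varphi(A)$ takes $\poly(L)$ operations to compute. Now apply
Lemma~\ref{lem:localise}.
\end{proof}

\subsection{The main approximation algorithm}\label{sec:algorithm}

\begin{algo}{$\Estimate(\calQ,\eps)$}{The input is a $k$-local system $\calQ$ with $m\ge1$ operators and a
number $\eps\in(0,1)$. The output is within $\eps$ of $Z(\calQ)$.}
\item Let $L=\lceil\log(m/\eps)\rceil+4$. Compute each $a_j$, and delete every $Q_j$ with $a_j\le2^{-L}$.
Renumber the remaining operators.
\item If $\sum_ja_j>\Delta L$, return $0$.
\item Compute the ranks. Use Corollary~\ref{cor:series} to compute $Z_{[m]}$ and $Z_\calL$ in $\calR$.
\item Compute $\ln Z_\calL$ and $Z_{[m]}/Z_\calL$ in $\calR$, and sum their coefficients to obtain
$\widehat\Lambda$ and $\widehat\Gamma$.
\item Compute a number $u$ within $2^{-L}$ of $e^{\widehat\Lambda}$, and return $u\,\widehat\Gamma$.
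\end{algo}

\begin{lemma}\label{lem:estimate}
For every $\gamma>0$, $\Estimate(\calQ,\eps)$ can be implemented with $O(m(m/\eps)^\gamma)$ operations, and its
output is within $\eps$ of $Z(\calQ)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:basic}(iv), step~(i) increases $Z(\calQ)$ by at most $m2^{-L}\le\eps/16$. If we return in
step~(ii), then the original value is at most $e^{-L}\le\eps$ by Lemma~\ref{lem:basic}(iii). Otherwise the
system is $L$-reduced. By Lemma~\ref{lem:truncate}, the output is then within $5\cdot2^{-L}\le5\eps/16$ of its
value, so the total error is less than $\eps$.

In step~(v) we have $\widehat\Lambda\le2^{-L}$. We take $u=0$ if $\widehat\Lambda<-L$, and otherwise sum $O(L)$
terms of the exponential series. Apart from the two applications of Corollary~\ref{cor:series}, the algorithm
thus uses $m\poly(L)$ operations. The bound follows since $2^L\le32m/\eps$.
\end{proof}

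\section{Counting satisfying assignments of bounded-width DNF formulas}\label{sec:dnf}

In this section we prove Theorem~\ref{thm:dnf}, by estimating the probability that a uniformly random
assignment satisfies a $k$-CNF formula. The branching rule and the charging argument are those of the
sparsification lemma of Impagliazzo, Paturi and Zane~\cite{IPZ}, with disjoint branches as in Dell et
al.~\cite{DHMTW}. What we add is a rule for discarding branches, which makes the analysis depend on the
precision rather than on the number of variables.

\subsection{The branching algorithm}

Let $k\ge2$. A \emph{clause} is a non-empty set of at most $k$ literals, no two of them complementary. A
\emph{formula} is a set of clauses, none of which contains another. For a set $H$ of literals, $\deg_j(H)$ is
the number of clauses of size $j$ in the current formula that contain~$H$.

Let $\alpha$ and $N$ be positive integers. Put $\beta_0=2k$ and $\theta_0=2$, and for $c\ge1$ let
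\[
 \beta_c=3\theta_{c-1}\beta_{c-1},\qquad\theta_c=\alpha\beta_c.
\]
Both sequences are increasing. Call a pair $(H,j)$ \emph{crowded} if $1\le|H|<j$ and
$\deg_j(H)\ge\theta_{j-|H|}$. To \emph{add} some clauses to a formula means to insert them and then delete
every clause which properly contains one of them.

\begin{algo}{$\Split(F,\rho)$}{The input is a formula $F$ and a set $\rho$ of literals. The output estimates
the probability of the event $\mathcal{E}(F,\rho)$ that $F$ is satisfied and all literals in $\rho$ are false.}
\item Greedily find a maximal family of clauses of $F$ with pairwise disjoint sets of variables. If it has at
least $N$ members, return $0$.
\item If no pair is crowded, compute $\Pr(\mathcal{E}(F,\rho))$ using Theorem~\ref{thm:ring}(ii), applied to
the variables occurring in $F$ or $\rho$, and return it.
\item Choose a crowded pair $(H,j)$ with $j$ as small as possible and, subject to that, $|H|$ as large as
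possible. Form $F_1$ from $F$ by adding the clause $H$. Form $F_2$ from $F$ by adding $C\setminus H$ for every
$C\in F$ with $|C|=j$ and $H\subseteq C$.
\item Return $\Split(F_1,\rho)+\Split(F_2,\rho\cup H)$.
\end{algo}

The event $\mathcal{E}(F,\rho)$ is the disjoint union of $\mathcal{E}(F_1,\rho)$ and
$\mathcal{E}(F_2,\rho\cup H)$, according to whether some literal of $H$ is true. The clauses added in one step
all have the same size, which is less than $j$. Each is a proper subset of a clause of $F$, so it contains no
clause of $F$. Hence $F_1$ and $F_2$ are formulas, and neither has more clauses than $F$. We call the two
recursive calls the \emph{first} and \emph{second} branches. A call \emph{survives} if it does not return in
step~(i).

\subsection{Analysis of recursion}

\begin{lemma}\label{lem:paths}
The path from the initial call to any surviving call has at most $\beta_{k-1}N$ branches, of which at most
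$kN/\alpha$ are second branches.
\end{lemma}
\begin{proof}
We first claim that, once a clause of size $c$ has been added on the path, all later formulas satisfy
\begin{equation}\label{eq:degree}
 \deg_c(H')\le2\theta_{c-|H'|}\qquad\text{whenever }1\le|H'|\le c.
\end{equation}
This is trivial if $|H'|=c$, so suppose that $|H'|<c$. Deletions cannot increase degrees, so it suffices to
consider a step with pair $(H,j)$ which adds clauses of size $c<j$. Before the step,
$\deg_c(H')<\theta_{c-|H'|}$, by the minimality of $j$. A first branch adds only one clause. In a second branch
we have $c=j-|H|$. No new clause contains $H'$ unless $H'\cap H=\emptyset$, and in that case the number which
do is $\deg_j(H\cup H')$. This is less than $\theta_{c-|H'|}$, by the maximality of $|H|$. The claim follows.

Let $n_c$ be the number of clauses of size $c$ added along the path. Each of these is either deleted when a
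smaller clause is added, or is present in the final formula. By~\eqref{eq:degree}, each smaller added clause
deletes at most $2\theta_{c-1}$ of them. Since the final call survives, there is a set of fewer than $2kN$
literals which meets every clause of its formula. By~\eqref{eq:degree} again,
\[
 n_c\le2\theta_{c-1}\Big(2kN+\sum_{i<c}n_i\Big).
\]
It follows by induction that $2kN+\sum_{i\le c}n_i\le\beta_cN$. Every branch adds a clause of size at most
$k-1$, which gives the first bound. A second branch which adds clauses of size $c$ adds at least
$\theta_c=\alpha\beta_c$ of them. There are thus at most $N/\alpha$ such branches for each $c$, which gives the
second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dnf}]
We may assume that $k\ge2$. Discard all contradictory terms. If no term remains, or if some term is empty,
then the answer is $0$ or $1$, respectively. Otherwise the answer is at least $2^{-k}$. Let $F$ be the negation
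of the input, with redundant clauses removed. It suffices to estimate the probability that $F$ is satisfied to
additive error $2^{-k}\eps$, and for this we call $\Split(F,\emptyset)$.

Let $0<\gamma\le2^{-k-1}$, and write $\beta=\beta_{k-1}$. The recurrence gives
$3\alpha\beta=(36k\alpha)^{2^{k-2}}$, so we can choose $\alpha$ such that
$(3\alpha\beta)^{k/\alpha}\le2^\gamma$. For each $\ell\le\beta N$, the number of binary strings of length $\ell$
with at most $kN/\alpha$ ones is at most
\[
 (\alpha\beta)^{kN/\alpha}\Big(1+\frac1{\alpha\beta}\Big)^{\beta N}\le(3\alpha\beta)^{kN/\alpha}\le2^{\gamma N}.
\]
By Lemma~\ref{lem:paths}, there are at most $(\beta N+1)2^{\gamma N}$ surviving calls, and hence at most
$3(\beta N+1)2^{\gamma N}$ calls in all.

The only errors come from step~(i), and each discarded event has probability at most
$(1-2^{-k})^N\le2^{-N/2^k}$. The total error is therefore at most $3(\beta N+1)2^{-N/2^{k+1}}$. This is at most
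$2^{-k}\eps$ if we take $N=2^{k+2}\lceil\log(1/\eps)\rceil+N_0$, for a suitable constant $N_0=N_0(k,\gamma)$.

When step~(ii) returns, each literal lies in at most $k\theta_{k-1}$ clauses, and fewer than $2kN$ literals
meet all the clauses. So there are $O(N)$ clauses, and $|\rho|=O(N)$ by Lemma~\ref{lem:paths}. Treating $\rho$
as a set of negated unit clauses, we have a $k$-CNF formula on $O(N)$ variables. Theorem~\ref{thm:ring}(ii)
counts its satisfying assignments in time $O(2^{\gamma N})$. The rest of a call takes time $m\poly(\log m,N)$,
by sorting the subsets of the clauses. The total time is thus $m\,2^{2\gamma N}\poly(\log m,N)$, where
$2^{2\gamma N}=O(\eps^{-2^{k+3}\gamma})$. Since $\gamma$ can be arbitrarily small, the theorem follows from
Observation~\ref{obs:young}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

It remains to derive the results about circuits from Lemma~\ref{lem:estimate}.

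\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q_j=U^\dagger(I-O_j)U$, where $O_j$ acts on qubit~$j$. These operators commute, and
$0\preceq Q_j\preceq I$. Let $\supp(j)$ be the set of input qubits in the backward light cone of output
qubit~$j$. Gates outside this cone cancel, so $Q_j$ acts only on $\supp(j)$, and its matrix can be computed
with $O(1)$ operations. Each layer at most doubles the size of a backward or forward light cone. Hence
$\calQ=(Q_1,\dots,Q_n)$ is a $2^d$-local system, and $Z(\calQ)=\mu$. The theorem follows from
Lemma~\ref{lem:estimate} and Observation~\ref{obs:young}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For~(i), run $\Estimate$ with errors $\eps2^{-i}$ for $i=1,2,\dots$, and stop at the first output which is at
least $3\cdot2^{-i}$. At that point $\mu\ge2^{-i}$, so the relative error is at most $\eps$. We stop as soon as
$2^{-i}\le\mu/4$, if not before. The bounds of Lemma~\ref{lem:estimate} form a geometric series with sum
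$O(n(n/(\mu\eps))^\gamma)$, and Observation~\ref{obs:young} applies.

For~(ii), the square of the required number is an output probability of $U_1^\dagger U_2$ or of $U^\dagger PU$.
These circuits have depth at most $2d+1$. Estimate this probability to additive error $\eps^2/4$, replace the
estimate by the nearest point of $[0,1]$, and compute its square root to within $\eps/2$ by bisection.
\end{proof}

The unit-cost model does not hide large numbers. Suppose that the entries of the gates and of the $O_j$ are
Gaussian rationals with a common denominator of at most $\ell$ bits. Then the $Q_j$ have a common denominator
$q\le2^{O(\ell)}$. If we multiply each $f_j$ in Lemma~\ref{lem:few} by $q$, then the answer has Gaussian
integer coefficients of $O(\ell|Y|)$ bits. Lemma~\ref{lem:holant} uses only ring operations, so it can be run
modulo a power of two of that length. The coefficients of $\varphi(A)$ in $\calR$ have denominators dividing
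$s!\,q^s$, and only boundedly many series operations in $\calR$ follow. As $|Y|$ is at most an arbitrarily small
power of $n/\eps$, up to a constant factor, Theorem~\ref{thm:main} also holds for bit complexity, with an extra
factor of $\poly(\ell)$.

Theorem~\ref{thm:ring} enters the proof of Theorem~\ref{thm:main} only through Lemma~\ref{lem:holant}. Without
it, we can list the at most $2^{3W}$ sets of cost at most $W$ directly, by~\eqref{eq:count}. Since
$W=O(\log(n/\eps))$, this gives the self-contained bound $(n/\eps)^{O(1)}$ mentioned in the introduction, with
an exponent that depends on the depth.

The main question left open is the sign of a mean value. Lemma~\ref{lem:basic}(iii) needs the operators $O_j$
to be positive semidefinite, and the reduction in Corollary~\ref{cor:main}(ii) loses the phase. We do not know
whether, for unrestricted connectivity, a classical polynomial-time algorithm can decide which of $+1$ and $-1$
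a Pauli expectation value equals, even when it is promised to be one of the two.

\begin{thebibliography}{99}

\bibitem{Barvinok}
A.~Barvinok.
\newblock \emph{Combinatorics and Complexity of Partition Functions}.
\newblock Springer, 2016.

\bibitem{BHMT}
G.~Brassard, P.~H{\o}yer, M.~Mosca and A.~Tapp.
\newblock Quantum amplitude amplification and estimation.
\newblock \emph{Contemporary Mathematics}, 305:53--74, 2002.

\bibitem{BGL}
S.~Bravyi, D.~Gosset and Y.~Liu.
\newblock Classical simulation of peaked shallow quantum circuits.
\newblock In \emph{Proc. STOC}, 2024.

\bibitem{BGM}
S.~Bravyi, D.~Gosset and R.~Movassagh.
\newblock Classical algorithms for quantum mean values.
\newblock \emph{Nature Physics}, 17:337--341, 2021.

\bibitem{Claude}
Claude (Anthropic).
\newblock A $2^{o(n)}$ time algorithm for 3-SAT.
\newblock Preprint, October 2026.

\bibitem{CC}
N.~J. Coble and M.~Coudron.
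\newblock Quasi-polynomial time approximation of output probabilities of geometrically-local, shallow quantum
circuits.
\newblock In \emph{Proc. FOCS}, 2021.

\bibitem{DETT}
A.~De, O.~Etesami, L.~Trevisan and M.~Tulsiani.
\newblock Improved pseudorandom generators for depth 2 circuits.
\newblock In \emph{Proc. APPROX--RANDOM}, 2010.

\bibitem{DHMTW}
H.~Dell, T.~Husfeldt, D.~Marx, N.~Taslaman and M.~Wahl\'en.
\newblock Exponential time complexity of the permanent and the Tutte polynomial.
\newblock \emph{ACM Trans. Algorithms}, 10(4), 2014.

\bibitem{Dobrushin}
R.~L. Dobrushin.
\newblock Estimates of semi-invariants for the Ising model at low temperatures.
\newblock In \emph{Topics in Statistical and Theoretical Physics}. AMS, 1996.

\bibitem{DTSCC}
S.~Dontha, S.~J.~S. Tan, S.~Smith, S.~Choi and M.~Coudron.
\newblock Approximating output probabilities of shallow quantum circuits which are geometrically-local in any
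fixed dimension.
\newblock In \emph{Proc. TQC}, 2022.

\bibitem{Gaspers}
S.~Gaspers.
\newblock A refutation of \#ETH via Ring CSPs, and its algorithmic consequences.
\newblock arXiv:2612.34699, 2026.

\bibitem{HPR}
T.~Helmuth, W.~Perkins and G.~Regts.
\newblock Algorithmic Pirogov--Sinai theory.
\newblock \emph{Probab. Theory Related Fields}, 176:851--895, 2020.

\bibitem{IPZ}
R.~Impagliazzo, R.~Paturi and F.~Zane.
\newblock Which problems have strongly exponential complexity?
\newblock \emph{J. Comput. System Sci.}, 63(4):512--530, 2001.

\bibitem{KLM}
R.~M. Karp, M.~Luby and N.~Madras.
\newblock Monte-Carlo approximation algorithms for enumeration problems.
\newblock \emph{J. Algorithms}, 10(3):429--448, 1989.

\bibitem{KPSXZ}
M.~Kundu, F.~Panolan, S.~Saurabh, J.~Xue and M.~Zehavi.
\newblock After ETH: Foundations of subexponential parameterized algorithms.
\newblock arXiv:2612.03668, 2026.

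\bibitem{LV}
M.~Luby and B.~Veli\v{c}kovi\'c.
\newblock On deterministic approximation of DNF.
\newblock \emph{Algorithmica}, 16:415--433, 1996.

\bibitem{MW}
R.~L. Mann and G.~Waite.
\newblock Approximate counting in local lemma regimes.
\newblock Preprint, 2025.

\bibitem{OpenAI}
OpenAI.
\newblock The Exponential Time Hypothesis is false.
\newblock Preprint, October 2026.

\bibitem{PR}
V.~Patel and G.~Regts.
\newblock Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials.
\newblock \emph{SIAM J. Comput.}, 46(6):1893--1919, 2017.

\bibitem{TD}
B.~M. Terhal and D.~P. DiVincenzo.
\newblock Adaptive quantum computation, constant depth quantum circuits and Arthur--Merlin games.
\newblock \emph{Quantum Inf. Comput.}, 4(2):134--145, 2004.

\bibitem{Trevisan}
L.~Trevisan.
\newblock A note on approximate counting for $k$-DNF.
\newblock In \emph{Proc. APPROX--RANDOM}, 2004.

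\end{thebibliography}
\end{document}
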